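# Classification of free quasi-free states and superrigidity of free Araki–Woods factors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify all free Araki–Woods factors with separable predual up to state-preserving isomorphism, by an explicit spectral invariant. In particular, all representations with absolutely continuous spectrum give the same factor. We classify the factors themselves when the almost periodic part has dimension at least two, and for a large class of weakly mixing representations. For a generic spectral measure, and for the Cantor measure, the factor remembers the representation, and all its automorphisms are Bogoljubov modulo inner ones.

## 1. Introduction

A *representation* is a strongly continuous orthogonal representation $U$ of $\mathbb R$ on a separable real Hilbert space. Shlyakhtenko [Sh97] associated with $U$ the free Araki–Woods algebra $\Gamma(U)$ and its free quasi-free state $\varphi_U$. In this introduction all representations have dimension at least two, so $\Gamma(U)$ is a factor.

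Write $U_t=e^{itA}$ on the complexification $H$. Let $\mu$ be a symmetric probability measure in the spectral class of $A$, and let $m_U$ be the multiplicity function. Decompose $U=U_{ap}\oplus U_c$ into its almost periodic and weakly mixing parts. Let $\Lambda=\Lambda_U\subset\mathbb R$ be the group generated by the eigenvalues of $A$.

### Previous results

Houdayer [Ho09] proved that free Araki–Woods factors of type $\mathrm{III}_1$ have trivial bicentralizer. Houdayer and Marrakchi [HM] have since proved this for all $\mathrm{III}_1$ factors. Thus these factors have states with large centralizer even when $\varphi_U$ has trivial centralizer. Their classification comes down to two further questions about states: does $\Gamma(U)$ remember $\varphi_U$, and what does $\varphi_U$ remember about $U$?

- For nontrivial almost periodic $U$, the group $\Lambda_U$ is a complete invariant [Sh97]. Trivial representations give the free group factors, which OpenAI recently proved to be isomorphic [OAI]; see also [Sh26].
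- Some other examples are distinguished by Connes' $\tau$-invariant or by properties of the continuous core [Sh99, Sh04, Ho10, Ha].
- The strongest classification theorem is due to Houdayer, Shlyakhtenko and Vaes [HSV]. It covers the case where $\Lambda_U\ne0$ and the continuous part of $\mu$ satisfies $\mu_c*\mu_c\ll\mu_c$. Isono [Is] recently extended its non-isomorphism part to $q$-Araki–Woods factors.

As [HSV] points out, there was not even a conjectural classification in general. To our knowledge, no weakly mixing representation was known to be determined by its factor, and it was open whether $\Gamma(\lambda)\cong\Gamma(\lambda\oplus\lambda)$ for the regular representation $\lambda$.

### The invariant

If $U_c=0$, put $U^\sharp=0$. Otherwise the measure
$$\kappa=\kappa_U=\sum_{n\ge0}2^{-n-1}\mu^{*n}$$
has full support, and its set of atoms is $\Lambda$. Write $x\preceq y$ if the limit
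$$\delta(x,y)=\lim_{\varepsilon\to0}\frac{\kappa((y-\varepsilon,y+\varepsilon))}{\kappa((x-\varepsilon,x+\varepsilon))}$$
exists and is finite. This is a preorder. Write $x\sim y$ if $x\preceq y\preceq x$. With $\Sigma=\{d\mu/d\kappa>0\}$, put
$$\begin{aligned}
\Pi&=\{y\notin\Lambda:\ \kappa\{z:\ y-z\in\Sigma,\ y-z\sim y\}>0\},\\
\Phi&=\{y\notin\Lambda:\ \kappa\{z\neq0:\ y-z\sim y\}>0\}.
\end{aligned}$$
For a Borel set $F$, let $\rho_F$ be the representation with spectral measure $\kappa|_{F\cup-F}$ and infinite multiplicity. Define
$$U^\sharp=U_c\oplus\rho_{\Pi\cap\Phi}.$$
Since $\Sigma\setminus\Lambda\subset\Pi$, the multiplicity of $U^\sharp$ is $\infty$ on $\Pi\cap\Phi$, is $m_U$ on $\Pi\setminus\Phi$, and is $0$ elsewhere.

### Results

**Theorem A.** *There is a state-preserving isomorphism $(\Gamma(U),\varphi_U)\cong(\Gamma(V),\varphi_V)$ if and only if*
$$\Lambda_U=\Lambda_V,\qquad \min(2,\dim U_{ap})=\min(2,\dim V_{ap}),\qquad U^\sharp\cong V^\sharp .$$

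**Corollary B.** *If $U$ has absolutely continuous spectrum, of any multiplicity, then $(\Gamma(U),\varphi_U)\cong(\Gamma(\lambda),\varphi_\lambda)$. More generally, if the absolutely continuous part of $U$ is nonzero, then $(\Gamma(U),\varphi_U)$ depends only on the singular part of $U$.*

In the remaining statements, isomorphisms need not preserve states, and $V$ is arbitrary.

**Theorem C.** *Suppose $\dim U_{ap}\ge2$. Then $\Gamma(U)\cong\Gamma(V)$ if and only if $\dim V_{ap}\geq 2$, $\Lambda_U=\Lambda_V$, and $(U^\sharp)^{\oplus k}\cong (V^\sharp)^{\oplus l}$ for some integers $k,l\ge1$.*

**Theorem D.** *Suppose some sequence $U_{t_n}$ converges weakly to an operator $T\ne0$ with $\|T\xi\|<\|\xi\|$ for all $\xi\neq0$. Then every isomorphism $\Gamma(V)\to\Gamma(U)$ becomes state-preserving after composition with an inner automorphism. Hence $\Gamma(U)\cong\Gamma(V)$ if and only if $V$ is weakly mixing and $U^\sharp\cong V^\sharp$.*

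The hypothesis holds for every mildly mixing representation that is not mixing.

**Corollary E (superrigidity).** *If moreover $T$ is injective, then $\Gamma(U)\cong\Gamma(V)$ if and only if $U\cong V$. Every isomorphism is a Bogoljubov isomorphism composed with an inner automorphism, and $\operatorname{Out}(\Gamma(U))$ is the group of orthogonal operators commuting with $U$.*

Corollary E applies to a generic spectral measure and to the Cantor measure, with any multiplicity function. So the Cantor measure with multiplicities $1,2,\dots,\infty$ gives pairwise non-isomorphic factors, while Lebesgue measure gives only one.

Theorem A has no exceptions, but the classification without states remains incomplete. For example, we do not classify the factors of mixing representations with a nonzero singular part. The theorem of [OAI] is used only when $\Lambda_U=0$ and $\dim U_{ap}\geq2$.

## 2. Preliminaries

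Inner products are linear in the first variable. Let $J$ be the conjugation of $H$, so that $JAJ=-A$. Put $S=Je^{A/2}$ and $S'=Je^{-A/2}$. On the full Fock space $\mathcal F(H)$, with vacuum $\Omega$, let $\ell$ and $r$ be the left and right creation operators. For $\xi\in H$ with bounded spectrum, that is, bounded spectral support for $A$, put
$$W(\xi)=\ell(\xi)+\ell(S\xi)^*,\qquad R(\xi)=r(\xi)+r(S'\xi)^*.$$
The $W(\xi)$ generate $\Gamma(U)$, the $R(\xi)$ generate its commutant, and $\varphi_U$ is the vacuum state. We have $\Delta^{it}=\bigoplus_nU_t^{\otimes n}$, so $\kappa$ represents the spectral class of $\log\Delta$. The modular conjugation, also written $J$, reverses tensors and applies $J$ to each factor.

We use the following facts; see [Sh97, Va].

* **(F1)** $\Gamma(U\oplus V)=\Gamma(U)*\Gamma(V)$ with the free product state. The algebra $\Gamma(U)$ is diffuse abelian if $\dim U=1$, a non-injective factor if $\dim U\ge2$, and of type III if $U$ is nontrivial.
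* **(F2)** The centralizer of $\varphi_U$ lies in $\Gamma(U_{ap})$. It is $\mathbb C$, diffuse abelian, or a non-injective $\mathrm{II}_1$ factor according as $\dim U_{ap}$ is $0$, $1$, or at least $2$.
* **(F3)** If $\Lambda\ne0$, the pair $(\Gamma(U_{ap}),\varphi)$ depends only on $\Lambda$.

We also use [OAI, Sh26], together with the compression formula of [Dy, Ra]:

* **(F4)** The factors $L(\mathbb F_k)$, $2\le k\le\infty$, and their nonzero corners are all isomorphic.

**Lemma 2.1.** *Assume $U_c\ne0$.*

1. *For each $z$, we have $x\preceq x+z$ for $\kappa$-a.e. $x$.*
2. *Translation by $z$ carries the measure $\delta(x,x+z)\,d\kappa(x)$ on $\{x:x\sim x+z\}$ to $\kappa$ on $\{y:y-z\sim y\}$. Hence a Borel subset of $\{(x,z):x\sim x+z\}$ is $\kappa\otimes\kappa$-null exactly when its image under $(x,z)\mapsto(x+z,z)$ is null.*
3. *$\Lambda$ is a single $\sim$-class.*
4. *Replacing $\kappa$ by an equivalent finite measure leaves $\preceq$ unchanged on a conull set, and changes $\Pi$ and $\Phi$ only by null sets.*

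*Proof.* By the differentiation theorem for Radon measures [Ma, Theorem 2.12], the derivative of a finite measure $\nu$ with respect to $\kappa$ exists and is finite $\kappa$-a.e. On the set where this holds, it is the density of $\nu$. Apply this to $\nu=\kappa(\cdot+z)$ for (1) and (2). For (4), apply it to the equivalent measure and use $\kappa*\kappa\ll\kappa$. Part (3) is immediate. ∎

## 3. The principal subspace

In this section $U_c\neq0$. Realize $H$ as $L^2(X)$ so that $A$ is multiplication by a function $a$, and $J\xi(c)=\overline{\xi(\bar c)}$ for a measure-preserving involution with $a(\bar c)=-a(c)$. Then $\mathcal F(H)$ is the $L^2$-space of finite words in the alphabet $X$. The *frequency* $a(w)$ of a word is the sum of the frequencies of its letters, and $\bar w$ is the reversed conjugate word. Lemma 2.1(1) gives:

$$\text{for a.e. }w,\text{ the sum of the frequencies of any subset of its letters is }\preceq a(w).\tag{3.1}$$

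Call $w$ *principal* if $a(w)\notin\Lambda$ and some letter $c$ of $w$ satisfies $a(c)\sim a(w)$. Let $\mathcal P_U\subset\mathcal F(H)$ consist of the functions supported on principal words, and put $\mathcal N_U=\mathcal P_U^\perp$. The next result says that $\mathcal P_U$ depends only on the algebra and its state.

**Proposition 3.1.** *Let $q$ be a projection in the centralizer of $\psi=\varphi_V\otimes\operatorname{Tr}$ on $\Gamma(V)\otimes M_n$. Let $\theta:\Gamma(U)\to q(\Gamma(V)\otimes M_n)q$ be an isomorphism with $\psi\circ\theta=\psi(q)\varphi_U$, and assume that $\kappa_U$ and $\kappa_V$ are equivalent. Then the induced map of $L^2$-spaces sends $\mathcal N_U$ into $\mathcal N_V\otimes M_n$.*

*In particular, every state-preserving isomorphism $\Gamma(U)\to\Gamma(V)$ maps $\mathcal P_U$ onto $\mathcal P_V$.*

*Proof.* By Lemma 2.1(4), we may use the same $\kappa$ for $U$ and $V$. We suppress $\theta$ and write the proof for $n=1$, $q=1$. In general, functions of $V$-words are matrix-valued and one takes the trace of the integrand in (3.3); nothing else changes.

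Fix $\xi\in H$ with bounded spectrum. For vectors $b,\zeta$, we compute
$$(s,t)\longmapsto\langle\sigma_s(W(\xi))\Delta^{it}b,\zeta\rangle\tag{3.2}$$
in each of the two Fock structures.

*Computation with $U$-words.* For a Borel set $B\subset\mathbb R^2$, let $\ell_B(\xi)b$ be the restriction of $\xi\otimes b$ to the words $cw$, with first letter $c$, for which $(a(c),a(w))\in B$. Put
$$B'=\{(x,z):(-x,x+z)\in B\},\qquad L_B=\ell_B(\xi)+\ell_{B'}(S\xi)^*.$$
Then $B\mapsto\langle L_Bb,\zeta\rangle$ is a complex measure whose Fourier transform is (3.2).

*Computation with $V$-words.* Now regard $\xi,b,\zeta$ as functions of $V$-words. Assume that $\zeta$ is supported on words of bounded length whose letters have bounded frequencies. The Wick formula reads
$$\langle W(\xi)b,\zeta\rangle=\iiint e^{a(w)/2}\,\xi(uw)\,b(\bar wv)\,\overline{\zeta(uv)}\;du\,dw\,dv,\tag{3.3}$$
where $u,w,v$ range over all $V$-words.

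On the support of the integrand, $a(u)$ and $a(uw)$ are bounded, hence so is $a(w)$. Fix the lengths of $u$ and $v$, and apply Cauchy–Schwarz first in $w$ and then in $(u,v)$. This bounds the integral of the absolute value by a constant times $\|\xi\|\|b\|\|\zeta\|$.

To justify (3.3), start with the same formula for a $V$-Wick polynomial $y$ in place of $W(\xi)$, and for $b$ a finite sum of tensors of vectors with bounded spectrum. For such $b$, both sides are continuous in $y\Omega$, so the formula holds for $y=W(\xi)$. The bound just obtained extends it to all $b$.

By uniqueness of Fourier transforms, $\langle L_Bb,\zeta\rangle$ is the integral (3.3) restricted to
$$(x,z):=(a(uw),a(\bar wv))\in B.$$
Note that $x+z=a(uv)$.

*Comparison.* Let $\zeta\in\mathcal P_V$. Some letter of $uv$ has frequency $\sim x+z$. By (3.1), almost everywhere, $x+z\preceq x$ if this letter is in $u$, and $x+z\preceq z$ if it is in $v$. Put
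$$B_0=\{x+z\not\preceq x,\ x+z\not\preceq z\},\qquad B_1=\{x+z\not\preceq x,\ x+z\sim z\}.$$
The integral over $B_0$ vanishes. Over $B_1$ the letter lies in $v$, so $\bar wv$ is principal, and the integral vanishes if $b\in\mathcal N_V$. The vectors $\zeta$ under consideration are dense in $\mathcal P_V$. Thus
$$L_{B_0}\mathcal F(H)\subset\mathcal N_V,\qquad L_{B_1}(\mathcal F(H)\cap\mathcal N_V)\subset\mathcal N_V.\tag{3.4}$$

On the $U$ side, $\ell_{B_0'}(S\xi)=0$ by (3.1). Also, $\ell_{B_1'}(S\xi)$ preserves $\mathcal P_U$, because it only creates words $cw$ with $a(cw)\sim a(w)$. Its adjoint therefore preserves $\mathcal N_U$ and lowers length.

We prove $\mathcal N_U\cap H^{\otimes k}\subset\mathcal N_V$ by induction on $k$. Vectors with spectral measure carried by $\Lambda$, including $\Omega$, lie in $\mathcal N_V$. Almost every non-principal word $cw$ with frequency outside $\Lambda$ falls into one of two cases: $(a(c),a(w))\in B_0$, or $(a(c),a(w))\in B_1$ and $w$ is non-principal. So for the step from $k$ to $k+1$ it suffices to treat the vectors
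$$\ell_{B_0}(\xi)b=L_{B_0}b\qquad(b\in H^{\otimes k})$$
and
$$\ell_{B_1}(\xi)b=L_{B_1}b-\ell_{B_1'}(S\xi)^*b\qquad(b\in\mathcal N_U\cap H^{\otimes k}).$$
They lie in $\mathcal N_V$ by (3.4) and the induction hypothesis for $k$ and $k-1$. The last assertion of the proposition follows by symmetry. ∎

**Lemma 3.2.** *The spectral class of $\log\Delta$ on $\mathcal P_U$ is that of $\kappa|_\Pi$. If $\Lambda\ne0$, then $\Phi$ is conull in $\mathbb R\setminus\Lambda$. If $\Lambda=0$ and $P=\Gamma(U_{ap})$ is the centralizer, then for every Borel set $E$ disjoint from $\Phi\cup\{0\}$,*
$$1_E(\log\Delta)\,\mathcal P_U=L^2(P)\otimes1_E(A)H\otimes L^2(P).\tag{3.5}$$

*Proof.* In a principal word, let $x$ be the frequency of a letter as in the definition, and let $z$ be the sum of the other frequencies. The spectral class of $\mathcal P_U$ is the image under addition of $\mu\otimes\kappa$ restricted to $\{x\notin\Lambda,\ x\sim x+z\}$. By Lemma 2.1(2), it is the class of $\kappa|_\Pi$.

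The second assertion holds because $\kappa$ is quasi-invariant under its group of atoms.

Suppose a principal word of frequency $y$ has, besides the letter of frequency $x\sim y$, another letter of frequency $z\ne0$. By (3.1), $x\preceq y-z\preceq y$ almost everywhere, so $y-z\sim y$. Lemma 2.1(2) and Fubini's theorem give $y\in\Phi$ almost everywhere. Thus outside $\Phi$, the principal words are those with exactly one letter of nonzero frequency. This is (3.5). ∎

*Proof of necessity in Theorem A.* The state determines the class of $\kappa$. This determines $\Lambda$, whether $U_c=0$, and $\Phi$. By (F2), the state determines $\min(2,\dim U_{ap})$. By Proposition 3.1 and Lemma 3.2, it determines $\Pi$ and the modules (3.5) over $P\,\bar\otimes\,P^{op}\,\bar\otimes\,L^\infty(\kappa)$. The von Neumann dimension of (3.5) is $\int_Em_U\,d\kappa$. So the state determines $m_U$ on $\Pi\setminus\Phi$, and hence $U^\sharp$. ∎

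## 4. Absorption

All isomorphisms of von Neumann algebras in this section preserve the states.

### 4.1. Fock spaces of bimodules

We recall the operator-valued construction of [Sh99, KW]. Let $P$ be a von Neumann algebra with a faithful normal state and modular group $\sigma$. Let $\mathcal B$ be a Hilbert $P$-bimodule with a unitary group $\Delta^{it}$, called its *flow*, and a conjugation $J$ commuting with the flow, such that
$$\Delta^{it}(a\zeta b)=\sigma_t(a)(\Delta^{it}\zeta)\sigma_t(b),\qquad J(a\zeta b)=b^*(J\zeta)a^*.$$
Extend $J$ to $\mathcal F_P(\mathcal B)=L^2(P)\oplus\bigoplus_{n\geq1}\mathcal B^{\otimes_Pn}$ by reversing tensors. If $\zeta\in\operatorname{dom}\Delta^{1/2}$ and both $\zeta$ and $\zeta^\flat=J\Delta^{1/2}\zeta$ are left bounded, put $W(\zeta)=\ell(\zeta)+\ell(\zeta^\flat)^*$. Let $\Gamma_P(\mathcal B)$ be the von Neumann algebra generated by $P$ and all these operators.

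**Lemma 4.1.** *If a von Neumann subalgebra $M\subset\Gamma_P(\mathcal B)$ satisfies $JMJ=M'$, then $M=\Gamma_P(\mathcal B)$.*

*Proof.* It suffices to show that $\Gamma_P(\mathcal B)$ commutes with $J\Gamma_P(\mathcal B)J$. The only commutator that needs checking is $[W(\zeta),JW(\eta)J]$. It vanishes on tensors of positive length and preserves $L^2(P)$. For analytic $a,b\in P$, its matrix coefficient at $(a\Omega,b\Omega)$ is
$$\langle aJ\eta,\zeta^\flat\sigma_{i/2}(b)\rangle-\langle\zeta\sigma_{i/2}(a),b\Delta^{1/2}\eta\rangle.$$
Both terms equal $\langle\sigma_{-i/2}(b^*)(\Delta^{1/2}\zeta)a,\eta\rangle$. ∎

Let $P=\Gamma(U_0)$. For a unitary representation of $\mathbb R$ on $L$, put
$$\mathcal B_P(L)=L^2(P)\otimes L\otimes L^2(P),$$
with the outer actions of $P$ and the diagonal flow. Regrouping tensors identifies $\mathcal F(H_0\oplus H_1)$ with $\mathcal F_P(\mathcal B_P(H_1))$. Lemma 4.1 then gives $\Gamma(U_0\oplus U_1)=\Gamma_P(\mathcal B_P(H_1))$.

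Write $\Gamma(L\oplus\bar L)$ for the algebra of the representation with complexification $L\oplus\bar L$. The direct sum of a bimodule isomorphism and its conjugate commutes with $J$. Hence
$$\mathcal B_P(L)\cong\mathcal B_P(L')\text{ as bimodules with flows}\ \Longrightarrow\ P*\Gamma(L\oplus\bar L)\cong P*\Gamma(L'\oplus\bar L').\tag{4.1}$$

### 4.2. A properly infinite commutant

Assume $U_c\neq0$ for the rest of this section. Multiplicities collapse because left and right Wick operators carry opposite modular weights, which no finite trace can accommodate.

**Lemma 4.2.** *Let $P=\Gamma(U_0)$. Suppose $H_0$ has an invariant subspace $L^2(Y,\nu)$, where $(Y,\nu)$ is a nonatomic probability space. Suppose the generator acts on it by a bounded function $z$ that is everywhere positive or everywhere negative. Let $G\subset Y\times\mathbb R$ be a measurable set of pairs $(\omega,x)$ with $x\sim x+z(\omega)$, and put*
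$$E=\{x:\nu\{\omega:(\omega,x)\in G\}>0\},\qquad F=\{y:\nu\{\omega:(\omega,y-z(\omega))\in G\}>0\}.$$
*Then, as bimodules with flows,*
$$\mathcal B_P(L^2(E,\kappa))\cong\mathcal B_P\big(L^2(E,\kappa)\oplus L^2(E\cup F,\kappa)^{\oplus\infty}\big).$$

*Proof.* Let $\mathcal R$ be the commutant of the two $P$-actions and the flow on $\mathcal B_P(L^2(\kappa))$. It contains $L^\infty(\kappa)$ and the flow-invariant elements of $P'\,\bar\otimes\,B(L^2(\kappa))\,\bar\otimes\,P$. Since $\mathcal R$ has separable predual, it suffices to show that $1_F$ lies under the central support of $1_E$, and that $1_E$ is properly infinite or zero.

By Lemma 2.1(2), the formula
$$(v_\omega f)(x)=1_G(\omega,x)\,\delta(x,x+z(\omega))^{1/2}f(x+z(\omega))$$
defines partial isometries on $L^2(\kappa)$. Their initial and final projections lie in $L^\infty(\kappa)$, and $e^{itx}v_\omega e^{-itx}=e^{-itz(\omega)}v_\omega$.

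Partition $Y$ into sets $Y_1,\dots,Y_n$ of measure $1/n$. On $L^2(\kappa)\otimes\mathcal F(H_0)$, let $C_j$ send $f\otimes e$ to the function $\omega\mapsto1_{Y_j}(\omega)v_\omega f\otimes e$, where the variable $\omega$ is a new first tensor factor in $L^2(Y)\subset H_0$. Define $D_j$ in the same way, with $e^{z(\omega)/2}v_\omega^*$ in place of $v_\omega$ and with the embedding $g\mapsto J\bar g$ of $L^2(Y)$ in $H_0$.

Put $X_j=C_j+D_j^*$. Its slice by $f,f'\in L^2(\kappa)$ is $W(\xi)$, where $\xi(\omega)=1_{Y_j}(\omega)\langle v_\omega f,f'\rangle$. So $X_j$ belongs to $B(L^2(\kappa))\,\bar\otimes\,P$ and is flow-invariant. Thus $X_j\in1_E\mathcal R1_F$.

The $C_j$ have mutually orthogonal ranges and norms $O(n^{-1/2})$, and so do the $D_j$. The columns $(C_j^*)_j$ and $(D_j^*)_j$ therefore tend to zero in norm, while the columns $(C_j)_j$ and $(D_j)_j$ stay bounded. As $n\to\infty$, we obtain in norm
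$$\sum_jX_j^*X_j\to g:=\int v_\omega^*v_\omega\,d\nu,\qquad \sum_jX_jX_j^*\to g_+:=\int e^{z(\omega)}v_\omega v_\omega^*\,d\nu.\tag{4.2}$$
The same construction with right Wick operators on the first copy of $L^2(P)$ gives (4.2) with $g_+$ replaced by
$$g_-=\int e^{-z(\omega)}v_\omega v_\omega^*\,d\nu.$$

We have $F=\{g>0\}$. Put $F_\varepsilon=\{g>\varepsilon\}$. For large $n$, the column $(X_j)_j$ is bounded below on the range of $1_{F_\varepsilon}$. So $1_{F_\varepsilon}$ is subequivalent to $n$ copies of $1_E$. This proves the claim about central supports.

If $1_E$ is neither zero nor properly infinite, there is a normal tracial weight $\tau$ on $\mathcal R$ with $0<\tau(1_E)<\infty$. Then $\tau(1_{E\cup F_\varepsilon})<\infty$ as well. Repeat the construction with
$$G_\varepsilon=\{(\omega,x)\in G:x+z(\omega)\in F_\varepsilon\},$$
and let $E_\varepsilon,g^\varepsilon,g^\varepsilon_\pm$ be the resulting objects. All the operators now lie in a corner on which $\tau$ is bounded. Therefore (4.2) gives
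$$\tau(g^\varepsilon_+)=\tau(g^\varepsilon)=\tau(g^\varepsilon_-).$$
But $g_+^\varepsilon-g_-^\varepsilon$ has constant sign and support $E_\varepsilon$. So $\tau(1_{E_\varepsilon})=0$. By Lemma 2.1(2), the sets $E_\varepsilon$ increase to $E$ modulo null sets as $\varepsilon\downarrow0$. This contradicts $\tau(1_E)>0$. ∎

### 4.3. Completion of the proof of Theorem A

The next lemma is a standard approximate intertwining argument; compare [Sh26].

**Lemma 4.3.** *Let $M$ have separable predual. If $M\cong M*\Gamma(V_n^{\oplus\infty})$ for each $n$, then $M\cong M*\Gamma(\bigoplus_nV_n^{\oplus\infty})$.*

*Proof.* Put $M_n=M*\Gamma(\bigoplus_{k\le n}V_k^{\oplus\infty})$ for $0\le n\le\infty$. For finite $n$, the algebra $M_{n-1}\cong M$ has $\Gamma(V_n^{\oplus\infty})$ as a free factor. Fix its free complement and more and more copies of $V_n$, and reindex the remaining copies. This shows that the inclusion $M_{n-1}\subset M_n$ is a pointwise $L^2$-limit of isomorphisms.

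Choose an $L^2$-dense sequence $(x_k)$ in $M$, and $y_k\in M_k$ such that every tail of $(y_k)$ is $L^2$-dense in $M_\infty$. Inductively choose isomorphisms $\theta_n:M\to M_n$ with
$$\|\theta_n(x)-\theta_{n-1}(x)\|_2<2^{-n}\quad\text{for }x\in\{x_k,\ \theta_k^{-1}(y_k):k<n\}.$$
They converge pointwise $*$-strongly to a state-preserving embedding that intertwines the modular groups. Its range comes within $2^{-k}$ of $y_k$, so it is $L^2$-dense. By Takesaki's theorem on conditional expectations, the range is $M_\infty$. ∎

**Proposition 4.4.** $\Gamma(U)\cong\Gamma(U_{ap}\oplus U^\sharp)$.

*Proof.* If $\Lambda\ne0$, we may assume by (F3) that every eigenvalue has infinite multiplicity. Call a Borel set $F\subset\mathbb R\setminus\Lambda$ *absorbed* if $\Gamma(U)\cong\Gamma(U\oplus\rho_F)$. Subsets of absorbed sets are absorbed, and so are countable unions, by Lemma 4.3. So there is a largest absorbed set $\mathcal A$, modulo null sets. We must show $\Pi\cap\Phi\subset\mathcal A$.

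Let $I,Z$ be bounded open intervals with rational endpoints such that $0\notin I\cup Z$, $Z\cap(I\cup-I)=\emptyset$ and $\mu(Z)>0$. Decompose the complexification of $U\oplus\rho_{\mathcal A}$ as $H_0\oplus L\oplus\bar L$, where $L$ is the spectral subspace of $I$. Then $H_0$ contains a space $L^2(Y,\nu)$ as in Lemma 4.2, with $z$ distributed as the normalization of $\mu|_Z$. Take
$$G=\{(\omega,x):x\in I\cap(\Sigma\cup\mathcal A)\setminus\Lambda,\ x\sim x+z(\omega)\}.$$
The space $L^2(E,\kappa)$ embeds equivariantly in $L$. Lemma 4.2 and (4.1) show that $E\cup F$ is absorbed.

For $\kappa\otimes\mu$-a.e. $(x,z)$ with $x\notin\Lambda$ we have $|x|\ne|z|$. Varying $I$ and $Z$, we conclude that for $\kappa\otimes\mu$-a.e. $(x,z)$,
$$x\in(\Sigma\cup\mathcal A)\setminus\Lambda,\quad z\ne0,\quad x\sim x+z\quad\Longrightarrow\quad x,\ x+z\in\mathcal A.\tag{4.3}$$

Now consider $\kappa\otimes\mu^{\otimes n}$-a.e. $(x,z_1,\dots,z_n)$ with $x\sim x+z_1+\dots+z_n$. By Lemma 2.1(1), all partial sums $x+z_1+\dots+z_j$ are equivalent. Applying (4.3) at each nonzero step shows that (4.3) also holds for $\kappa\otimes\kappa$-a.e. $(x,z)$. The conclusion $x\in\mathcal A$ gives $\Sigma\cap\Phi\subset\mathcal A$. The conclusion $x+z\in\mathcal A$, together with Lemma 2.1(2), gives $\Pi\setminus\Sigma\subset\mathcal A$. ∎

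Proposition 4.4, (F1), (F3) and (F4) prove sufficiency in Theorem A.

*Proof of Corollary B.* The measure $\mu$ dominates $f\,dx$ for some nonzero bounded even function $f\ge0$. Since $f*f$ is continuous and positive near $0$, Lebesgue measure is absolutely continuous with respect to $\kappa$. By Lebesgue differentiation, one $\sim$-class is Lebesgue-conull. Hence $\Pi\cap\Phi$ is Lebesgue-conull, and $U^\sharp\cong U^\sharp\oplus\lambda^{\oplus\infty}$. Proposition 4.4 gives $\Gamma(U)\cong\Gamma(U\oplus\lambda^{\oplus\infty})$. The representation $U\oplus\lambda^{\oplus\infty}$ depends only on the singular part of $U$. ∎

## 5. Uniqueness of the state

We prove Theorem D. Identify $M=\Gamma(U)$ with $\Gamma(V)$, and write $\varphi=\varphi_U$ and $\psi=\varphi_V$. Let $K$ be the complexified space of $V$. The standard Hilbert space $\mathcal E$ of $M$ is both $\mathcal F(H)$, with vacuum $\Omega_\varphi$, and $\mathcal F(K)$, with vacuum $\Omega_\psi$. The hypothesis implies that $U$ has no eigenvectors, so $M^\varphi=\mathbb C$.

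Put $u_t=[D\varphi:D\psi]_t$ and $D_t=u_t\Delta_\psi^{it}$. This unitary group implements $\sigma^\varphi_t$ on $M$ and $\operatorname{Ad}\Delta_\psi^{it}$ on $M'$. We will make the creation operators of $U$ covariant for $D$ and show that they still have a vacuum vector. This will give the conjugating unitary.

### Step 1. Covariant creation operators

The Toeplitz algebra $\mathcal T=C^*(\ell(\xi):\xi\in H)$ is nuclear and carries the point-norm continuous action $\alpha_t=\operatorname{Ad}\Delta_\varphi^{it}$. Using an invariant mean on $\mathbb R$, define
$$\Psi(x)=\operatorname*{mean}_t\,D_t\alpha_{-t}(x)D_t^*\qquad(x\in\mathcal T).$$
This unital completely positive map satisfies $\Psi\circ\alpha_t=\operatorname{Ad}D_t\circ\Psi$. It is the identity on the $C^*$-algebra generated by the $W(\xi)$.

Let $\pi:\mathcal T\to B(\tilde{\mathcal E})$, with $\mathcal E\subset\tilde{\mathcal E}$, be its minimal Stinespring dilation. Then $\mathcal E$ reduces $\pi(W(\xi))$, which acts on it as $W(\xi)$. The formula $\tilde D_t\pi(x)e=\pi(\alpha_t(x))D_te$ extends $D$ to a strongly continuous unitary group. Write $\tilde\ell(\xi)=\pi(\ell(\xi))$. The map $\xi\otimes e\mapsto\tilde\ell(\xi)e$ is an isometry intertwining $U\otimes\tilde D$ with $\tilde D$.

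Similarly, average the right creation operators of $V$:
$$\tilde r(\eta)=\operatorname*{mean}_t\,D_t\,r(V_{-t}\eta)D_t^*\qquad(\eta\in K).$$
Then $R(\eta)=\tilde r(\eta)+\tilde r(S'\eta)^*$. The map $e\otimes\eta\mapsto\tilde r(\eta)e$ is a contraction intertwining $D\otimes V$ with $D$.

Pass to a subsequence so that $V_{t_n}\to T'$ and $\tilde D_{t_n}\to Z$ weakly. The operators $T,T',Z$ are normal, and $T,T'$ commute with the conjugations. Put $d=|Z|$ and
$$H_1=(\ker T)^\perp,\qquad K_1=(\ker T')^\perp,\qquad \mathcal E_1=\mathcal E\cap(\ker d)^\perp.$$
The intertwining relations pass to the weak limits and their adjoints. With the convention $0^{is}=0$, functional calculus gives
$$d^{is}\tilde\ell(\xi)=\tilde\ell(|T|^{is}\xi)d^{is},\qquad d^{is}\tilde r(\eta)=\tilde r(|T'|^{is}\eta)d^{is}\qquad(s\in\mathbb R).\tag{5.1}$$
In particular, $\tilde\ell(\xi)^*\mathcal E_1=0$ for $\xi\in\ker T$.

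### Step 2. We have $\mathcal E_1\ne0$ and $\dim K_1\ge2$

The argument uses the minimal tensor norm, as in Ozawa's proof of solidity [Oz]. Fix a free ultrafilter $\omega$ on $\mathbb N$ and define a state on $M\odot M'$ by
$$\Theta(x\otimes y)=\lim_{n\to\omega}\langle\sigma^\varphi_{t_n}(x)y\Omega_\varphi,\Omega_\varphi\rangle.$$

*The state $\Theta$ is not min-continuous.* Nonzero $U$-invariant subspaces are infinite-dimensional. So there is an infinite orthonormal sequence $(\xi_i)$ in $H$ with uniformly bounded spectrum and $\|T\xi_i\|\ge c>0$. Using the Wick operators of $U$, put
$$X_N=\sum_{i\le N}W(\xi_i)\otimes R(T\xi_i)^*.$$
Then $\Theta(X_N)=\sum_{i\le N}\|T\xi_i\|^2\ge c^2N$. On the other hand, $\|\sum\ell(\xi_i)\otimes y_i\|^2=\|\sum y_i^*y_i\|$, and $S$ is bounded on the span of the $\xi_i$. Hence $\|X_N\|_{\min}=O(\sqrt N)$.

Let $\mathcal A_l\subset M$ and $\mathcal A_r\subset M'$ be the unital $C^*$-algebras generated by the left and right Wick operators of $V$. They are weakly dense, and they are exact because they embed in Toeplitz algebras. The marginals of $\Theta$ are normal, so its GNS representation is normal on $M$ and on $M'$. A binormal representation that is min-continuous on weakly dense exact subalgebras is min-continuous [BO, Lemma 9.2.9 and Theorem 9.3.1]. Therefore
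$$\Theta\text{ is not min-continuous on }\mathcal A_l\odot\mathcal A_r.\tag{5.2}$$

On the Hilbert space ultrapower $\mathcal E^\omega$, let the left Toeplitz algebra of $K$ act by $\varrho(x)=(\Delta_\psi^{it_n}x\Delta_\psi^{-it_n})_n$. Let the right Toeplitz algebra of $K$ act by constant sequences. Then
$$\Theta(x\otimes y)=\langle\varrho(x)y\zeta,\zeta\rangle,\qquad\zeta=(u_{t_n}^*\Omega_\varphi)_n.$$
Let $\mathcal L$ be the closed span of $\varrho(\mathcal A_l)\mathcal A_r\Omega_\psi$. By induction on length, it is the closed span of the vectors
$$(V_{t_n}\eta_1\otimes\dots\otimes V_{t_n}\eta_k\otimes\eta_1'\otimes\dots\otimes\eta_l')_n,\qquad k,l\geq 0.$$
So $\mathcal L$ reduces both Toeplitz algebras. Commutators between their generators are multiples of the projection onto $\mathbb C\Omega_\psi\subset\mathcal L$. The two algebras therefore commute on $\mathcal L^\perp$. By nuclearity, the representation of $\mathcal A_l\odot\mathcal A_r$ on $\mathcal L^\perp$ is min-continuous.

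Suppose $\mathcal E_1=0$. Then
$$\langle\varrho(x)y\Omega_\psi,\zeta\rangle=\lim_n\langle D_{t_n}x\Omega_\psi,y^*\Omega_\varphi\rangle=0.$$
So $\zeta\in\mathcal L^\perp$, contradicting (5.2).

Suppose $\dim K_1\le1$. The automorphisms $\sigma^\psi_{t_n}$ converge pointwise weakly to a unital completely positive map $\Psi_0$ with range in the abelian algebra $\Gamma(V|_{K_1})$. The state $x\otimes y\mapsto\langle\Psi_0(x)y\Omega_\psi,\Omega_\psi\rangle$ is then min-continuous, and its GNS space is $\mathcal L$. So the representation on all of $\mathcal E^\omega$ is min-continuous, again contradicting (5.2).

### Step 3. Existence of a vacuum

Put
$$\mathcal E_0=\{e\in\mathcal E:\tilde\ell(\xi)^*e=0\text{ for all }\xi\in H\}.$$
We claim that $\mathcal E_0\neq0$.

Let $h=-\log|T|$ on $H_1$ and $h'=-\log|T'|$ on $K_1$. Both are nonnegative, and $h$ is injective by hypothesis. Call $\xi\in H_1$ *tame* if it has bounded spectrum and its spectral support for $h$ is compact in $(0,\infty)$. Call $\eta\in K_1$ *tame* if it has bounded spectrum and bounded spectral support for $h'$. Tame vectors are dense in $H_1$ and in $K_1$. The operators $S$ and $S'$ preserve spectral supports for $h$ and $h'$.

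We use Arveson spectra for the action $\operatorname{Ad}d^{-is}$ on operators on $(\ker d)^\perp$. Let $\xi$ be tame. By (5.1), this space reduces $\tilde\ell(\xi)$. Moreover, $\tilde\ell(\xi)$ has compact spectrum in $(0,\infty)$, and $\tilde\ell(S\xi)^*$ has compact spectrum in $(-\infty,0)$. Thus $\tilde\ell(\xi)$ is the positive spectral part of $\pi(W(\xi))$. The projection onto $\mathcal E$ commutes with $d$ and $\pi(W(\xi))$, so $\mathcal E_1$ reduces $\tilde\ell(\xi)$. By (5.1), $\mathcal E_1$ also reduces $\tilde r(\eta)$ for $\eta\in K_1$.

For tame $\xi,\eta$, consider on $\mathcal E_1$ the operator
$$C(\xi,\eta)=[\tilde\ell(\xi),R(\eta)]=-[\tilde\ell(S\xi)^*,R(\eta)].$$
The two expressions agree because $W(\xi)$ commutes with $R(\eta)$.

Suppose first that the supports of $\xi$ and $\eta$ for $h$ and $h'$ lie within $\varepsilon$ of $a>0$ and $b\ge0$, where $2\varepsilon<a$. The first expression has spectrum within $2\varepsilon$ of $\{a+b,a-b\}$. The second has spectrum within $2\varepsilon$ of $\{-a+b,-a-b\}$. A point in both sets must be within $2\varepsilon$ of both $a-b$ and $b-a$, hence within $2\varepsilon$ of $0$. Arbitrary tame vectors are finite sums of such vectors, with $\varepsilon$ as small as we wish. It follows that $C(\xi,\eta)$ commutes with $d$.

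Let $\xi'$ be tame. Since $\tilde\ell(\xi')^*\tilde\ell(\xi)$ is a scalar, its commutator with $R(\eta)$ vanishes. This gives
$$\tilde\ell(\xi')^*\,C(\xi,\eta)=C(S\xi',\eta)\,\tilde\ell(\xi).$$
The left side has spectrum in $(-\infty,0)$ and the right side has spectrum in $(0,\infty)$. So both vanish, and **the range of $C(\xi,\eta)$ lies in $\mathcal E_0$**.

Assume for contradiction that $\mathcal E_0=0$. Let $Q\subset M'$ be the von Neumann algebra generated by the $R(\eta)$ with $\eta$ tame. By Step 2 and (F1), $Q$ is a non-injective factor, and there is a faithful normal conditional expectation $E_Q:M'\to Q$. We have just shown that on $\mathcal E_1$, the algebra $Q$ commutes with $\tilde\ell(\xi)$ and $\tilde\ell(\xi)^*$ for $\xi\in H_1$.

The nonzero space $\mathcal E_1$ is invariant under all $\tilde\ell(\xi)^*$. So the $\pi(\mathcal T)$-invariant subspace $\mathcal E_2$ that it generates is the closed span of the vectors
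$$\tilde\ell(\xi_1)\cdots\tilde\ell(\xi_k)e,\qquad e\in\mathcal E_1,$$
where each $\xi_j$ is tame or is a vector of $\ker T$ with bounded spectrum. Substitute $\tilde\ell(\xi_1)=\pi(W(\xi_1))-\tilde\ell(S\xi_1)^*$ and induct on $k$. This shows that these vectors lie in $\mathcal E$, and that
$$y\,\tilde\ell(\xi_1)\cdots\tilde\ell(\xi_k)e=\tilde\ell(\xi_1)\cdots\tilde\ell(\xi_k)ye\qquad(y\in Q).$$

The projection $p$ of $\mathcal E$ onto $\mathcal E_2$ is therefore a nonzero element of $M'\cap Q'$. The commutant $\mathcal C$ of $\pi(\mathcal T)|_{\mathcal E_2}$ satisfies
$$Qp\subset\mathcal C\subset pM'p.$$
It is injective because $\mathcal T$ is nuclear. The element $E_Q(p)$ is a positive scalar, and $y\mapsto E_Q(p)^{-1}E_Q(y)p$ is a conditional expectation of $pM'p$ onto $Qp$. So $Q\cong Qp$ is injective, a contradiction.

### Step 4. The conjugating unitary

The space $\mathcal E_0$ is $D$-invariant. By the Wick formula,
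$$\langle xe,e'\rangle=\varphi(x)\langle e,e'\rangle\qquad(x\in M,\ e,e'\in\mathcal E_0).$$
Hence $v_e:x\Omega_\varphi\mapsto xe$ defines an element of $M'$, and
$$v_{e'}^*v_e=\langle e,e'\rangle1,\qquad v_{D_te}=D_tv_e\Delta_\varphi^{-it}.$$

Consider the form $(e,e')\mapsto\langle v_ev_{e'}^*\Omega_\psi,\Omega_\psi\rangle$ on $\mathcal E_0$. It is positive and nonzero. It is $D$-invariant because $\operatorname{Ad}D_t=\operatorname{Ad}\Delta_\psi^{it}$ on $M'$. Its trace is at most $1$, since orthonormal vectors give isometries with orthogonal ranges. So $D$ commutes with a nonzero positive trace-class operator on $\mathcal E_0$, and has a unit eigenvector $e\in\mathcal E_0$.

Put $v=v_e$. The isomorphism $\operatorname{Ad}v:M'\to vv^*M'vv^*$ intertwines $\operatorname{Ad}\Delta_\varphi^{it}$ with $\operatorname{Ad}\Delta_\psi^{it}$. Since $M^\varphi=\mathbb C$, the projection $vv^*$ is minimal in $JM^\psi J$. By (F2), $M^\psi$ is trivial or diffuse, so $vv^*=1$. The unitary $JvJ\in M$ thus conjugates $\sigma^\varphi$ to $\sigma^\psi$. A faithful normal state on a factor is determined by its modular group, so $\varphi$ and $\psi$ are unitarily conjugate. Together with Theorem A, this proves Theorem D. ∎

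### Proof of Corollary E

Let $\chi$ be the weak* limit of the functions $e^{it_nx}$ in $L^\infty(\kappa)$, so that $\chi(\log\Delta_\varphi)=\bigoplus_kT^{\otimes k}$. Then $0<|\chi|<1$ almost everywhere off $0$. Also $\chi(-z)=\overline{\chi(z)}$, and $\chi(x+z)=\chi(x)\chi(z)$ for $\kappa\otimes\kappa$-a.e. $(x,z)$.

By Lemma 2.1(2), almost every pair with $x\sim x+z$ also satisfies
$$\chi(x)=\chi(x+z)\chi(-z)=\chi(x)|\chi(z)|^2.$$
This forces $z=0$. So $\Phi$ is null.

By Theorem D, it suffices to consider a state-preserving isomorphism $\theta:\Gamma(V)\to\Gamma(U)$. Both centralizers are trivial, so (3.5) gives $\mathcal P_U=H$ and $\mathcal P_V=K$. By Proposition 3.1, $\theta$ induces a unitary $O:K\to H$. It intertwines the modular groups and the conjugations, so it comes from an orthogonal equivalence of $V$ with $U$. Since the vacuum is separating, $\theta(W(\eta))=W(O\eta)$, that is, $\theta$ is Bogoljubov.

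Finally, a state-preserving inner automorphism is implemented by a unitary in $M^\varphi=\mathbb C$, so it is trivial. This gives the description of $\operatorname{Out}(\Gamma(U))$. ∎

### Examples

1. *Mild mixing.* This means that no nonzero $\xi$ satisfies $U_{s_n}\xi\to\xi$ with $|s_n|\to\infty$. If $U$ is not mixing, it has a nonzero weak limit point $T$ at infinity. Then $T^*T$ is also a limit point at infinity, and $\|T\xi\|=\|\xi\|$ implies $T^*T\xi=\xi$. So Theorem D applies whenever $U$ is mildly mixing but not mixing.

2. *The Cantor measure.* Let $\mu$ be the law of $\sum_{k\ge1}\pm3^{-k}$ with independent fair signs, and let $t_n=2\pi3^n$. Then $e^{it_nx}$ depends only on the signs with $k>n$. It converges weakly to the constant $c=\prod_{k\ge1}\cos(2\pi3^{-k})$, and $0<|c|<1$. So Corollary E applies.

3. *Generic measures.* In the weak* space of symmetric probability measures on $[-1,1]$, let $O_k$ be the set of $\mu$ for which some $t$ satisfies $|\int(e^{itx}-\frac12)x^j\,d\mu|<1/k$ for $0\le j\le k$. This set is open. To see that it is dense, take finitely supported measures whose positive atoms are rationally independent and come in close pairs of equal mass. Kronecker's theorem gives $t$ for which $e^{itx}$ is near $e^{i\pi/3}$ and $e^{-i\pi/3}$ at the two points of each pair. On the dense $G_\delta$ set $\bigcap_kO_k$, Corollary E applies with $T=\frac12$.

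## 6. Proof of Theorem C

We use two results of [HSV].

* [HSV, Theorem A] If $\Lambda_U\ne0$ and $\Gamma(U)\cong\Gamma(V)$, then there is a state-preserving isomorphism.
* [HSV, Section 5] If a faithful normal state $\psi$ on $\Gamma(V)$ has non-injective centralizer, then a corner of $\psi$ is conjugate to a corner of $\varphi_V$ by a partial isometry. Here a corner of a state is its normalized compression by a nonzero projection in its centralizer.

If $\Lambda_U$ or $\Lambda_V$ is nonzero, Theorem C follows from the first result and Theorem A. Indeed, when $\Lambda\ne0$, every nonzero multiplicity of $U^\sharp$ is infinite by Lemma 3.2. So assume $\Lambda_U=\Lambda_V=0$. Write $M=\Gamma(U)$ and $N=\Gamma(V)$, with centralizers $P=\Gamma(U_{ap})$ and $Q=\Gamma(V_{ap})$.

*Necessity.* By the second result, a corner of $\varphi_U$ is isomorphic to a corner of $\varphi_V$. Hence $\dim V_{ap}\ge2$, and both $P$ and $Q$ are $\mathrm{II}_1$ factors. Amplify using partial isometries in $P$ and $Q$, and exchange $U$ and $V$ if necessary. We may then assume that $M=qNq$ with the normalized restricted state, where $q\in Q$.

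Choose partial isometries $v_1=q,v_2,\dots,v_n\in Q$ with $v_i^*v_i\le q$ and $\sum v_iv_i^*=1$. The map $y\mapsto(v_i^*yv_j)_{ij}$ identifies $N$ with a corner of $M\otimes M_n$. In particular, $\kappa_U$ and $\kappa_V$ are equivalent. If $U_c=0$, then $V_c=0$ and we are done.

Otherwise apply Proposition 3.1 to both embeddings. The spaces $\mathcal P_V$ and $\mathcal N_V$ are $Q$-bimodules, since $Q$ only creates and annihilates letters of frequency zero. We obtain $\mathcal N_U=q\mathcal N_Vq$, and hence $\mathcal P_U=q\mathcal P_Vq$. So $U$ and $V$ have the same sets $\Pi$ and $\Phi$.

The module $qL^2(Q)\otimes L^2(Q)q$ has dimension $\varphi_V(q)^{-2}$ over $P\,\bar\otimes\,P^{op}$. Therefore (3.5) gives
$$m_U=\varphi_V(q)^{-2}\,m_V\quad\text{a.e. on }\Pi\setminus\Phi.$$
If a finite nonzero multiplicity occurs on a non-null subset of $\Pi\setminus\Phi$, the constant is a rational number $l/k$, and $(U^\sharp)^{\oplus k}\cong(V^\sharp)^{\oplus l}$. Otherwise $U^\sharp\cong V^\sharp$.

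*Sufficiency.* Replacing $U_c$ by $U_c^{\oplus k}$ replaces $U^\sharp$ by $(U^\sharp)^{\oplus k}$. By Theorem A, it is enough to show $M\cong P*\Gamma(U_c^{\oplus k})$ when $U_c\ne0$.

Take a projection $p\in P$ of trace $k^{-1/2}$. Write the complexification of $U_c$ as $L\oplus\bar L$, where $L$ is the positive spectral subspace, and put $\mathcal B=\mathcal B_P(L\oplus\bar L)$. The algebra $pMp$ acts standardly on
$$p\mathcal F_P(\mathcal B)p=\mathcal F_{pPp}(p\mathcal Bp).$$
It is generated by $pPp$ and the operators $aW(\xi)b=W(a\otimes\xi\otimes b)$, with $a\in pP$ and $b\in Pp$. By Lemma 4.1, $pMp=\Gamma_{pPp}(p\mathcal Bp)$.

The bimodule $pL^2(P)\otimes L^2(P)p$ has dimension $k$, so it is a sum of $k$ coarse $pPp$-bimodules. Thus $p\mathcal B_P(L)p\cong\mathcal B_{pPp}(L^{\oplus k})$. As in (4.1), we get
$$pMp\cong pPp*\Gamma(U_c^{\oplus k}).$$
Finally, $pMp\cong M$ because $M$ is of type III, and $pPp\cong P$ by (F4). ∎
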